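\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage[title]{appendix}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\PP}{\mathrm{P}}
\newcommand{\ff}{\mathfrak{f}}
\DeclareMathOperator{\Cp}{Cap}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Var}{Var}

\title{\bf\Large Path-by-path capacity bounds and polar sets for non-linear systems driven by Gaussian noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $V$ be a Gaussian random field with critical dimension $Q$, such as fractional Brownian motion or the solution of a linear stochastic fractional heat equation, and let $A\subset\R^d$ be compact. We prove that, outside an event of small probability, the volume of $u(T)+A$ is bounded above and below by multiples of $\Cp_{d-Q}(A)$, \emph{simultaneously for all} fields $u$ on a box $T$ that are non-degenerately controlled by $V$ with given bounds. The field $u$ may depend arbitrarily on the whole path of $V$, and the sum $u(t)+a$ may be replaced by a non-linear function of $a$. Thus Kakutani's capacity criterion is a property of the path of the noise, inherited at once by all equations that are locally linearized by $V$. We deduce a characterization of the polar sets of general locally linearizable Wiener functionals, with no adaptedness or density estimates. We also give applications to singular systems of KPZ type and to rough flows.
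\end{abstract}

\noindent{\it Abbreviated title: Path-by-path capacity bounds}

\section{Introduction}

Let $u=(u_1,\dots,u_d)$ be the mild solution, started from zero, of
\begin{equation}\label{she}
\partial_t u=-(-\partial_x^2)^{\alpha/2}u+\sigma(u)\dot W+b(u),\qquad t>0,\ x\in\R .
\end{equation}
Here $1<\alpha\le 2$ and $\dot W$ is a $d$-dimensional space-time white noise. The coefficients are smooth, their derivatives of positive order are bounded, and $\sigma$ is bounded and uniformly elliptic. Let $T=I\times J$ be a non-trivial compact rectangle in $]0,\infty[\,\times\R$. A compact set $A$ is \emph{polar} if $\PP\{u(T)\cap A\neq\emptyset\}=0$. Building on Dalang, Khoshnevisan and Nualart \cite{DKN07,DKN09}, Dalang and Pu \cite[Theorem 1.5]{DP} showed that for $\eta>0$ and $A$ in a fixed cube,
\begin{equation}\label{dp}
c\,\Cp_{d-Q}(A)\le \PP\{u(T)\cap A\neq\emptyset\}\le C\,\mathscr H_{d-Q-\eta}(A),\qquad Q=\frac{2(\alpha+1)}{\alpha-1},
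\end{equation}
where $\mathscr H$ is Hausdorff measure and the capacity is defined in \eqref{cap}.

The model for such estimates is Kakutani's theorem, which identifies the polar sets of Brownian motion with the sets of zero capacity. Khoshnevisan and Shi \cite{KS} proved its analogue for the Brownian sheet. For a wide class of Gaussian fields, \eqref{dp} holds with $\eta=0$ \cite{BLX}, and polarity of points when $d=Q$ is studied in \cite{MT,DMX17,HLX}. For \eqref{she} with $\alpha=2$, Dalang, Mueller and Xiao \cite{DMX21} proved that almost all points are polar when $d=6$, and Dalang, Nualart and Pu \cite{DNP} removed $\eta$ when the components are independent.\footnote{Polarity of all points when $d=6$ is stated in the preprint \cite{LX}. The argument there uses an additivity formula for conditional expectations, \cite[(4.2)]{LX}, which does not hold for general random variables. We do not use that result.} Equations driven by fractional Brownian motion are treated in \cite{BNOT}. Each non-linear result rests on estimates made for one class of equations.

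These equations share one feature: at small scales, an increment of the solution is close to a matrix times the increment of a Gaussian field. Our aim is to show that this feature alone forces Kakutani's criterion, and that it does so path by path.

Let $\mathrm K_\beta(r)$ equal $r^{-\beta}$, $\log(e\vee r^{-1})$ or $1$ according as $\beta>0$, $\beta=0$ or $\beta<0$. Put
\begin{equation}\label{cap}
\Cp_\beta(A)=\Big[\inf_\nu\iint \mathrm K_\beta(|a-a'|)\,\nu(da)\nu(da')\Big]^{-1},
\end{equation}
where $\nu$ runs over the probability measures with compact support in $A$. Lebesgue measure is denoted by $|\cdot|$. Fix $H_1,\dots,H_N\in\,]0,1[$, and for $s,t\in\R^N$ set
\[
|t|_H=\sum_i|t_i|^{H_i},\qquad \Delta(s,t)=|t-s|_H,\qquad Q=\sum_i 1/H_i .
\]
We make the following hypothesis on the driving field.
\begin{enumerate}
\item[\textbf{G}] $V:\R^N\to\R^n$ is a continuous centered Gaussian field with i.i.d.\ components and stationary increments. Moreover
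\[
\E[(V_1(t)-V_1(s))^2]=\int|e^{i\xi\cdot t}-e^{i\xi\cdot s}|^2f(\xi)\,d\xi,\qquad f(\xi)\asymp|\xi|_H^{-Q-2}.
\]
\end{enumerate}
This holds for every fractional Brownian field. It also holds for the solution with stationary increments of \eqref{she} with $\sigma=\mathrm{Id}$ and $b=0$, and $Q$ is then as in \eqref{dp}; see Section \ref{sec:she}.

Let $T\subset\R^N$ be a compact box and $Y\subset\R^d$ a compact cube, both with non-empty interior. For $\kappa\in\,]0,\frac12]$ and $K\ge1$, set $m=\lceil 1+32d/\kappa\rceil$. Given the path $V$, let $\mathscr C_V(\kappa,K)$ be the set of maps $\Theta:T\times Y\to\R^d$ for which there is $\Sigma:T\times Y\to\R^{d\times n}$ such that, for all $s,t\in T$ and $a,a'\in Y$:
\begin{enumerate}
\item[\textbf{C1}] $|\Theta(t,a)-\Theta(s,a)-\Sigma(s,a)(V(t)-V(s))|\le K\Delta(s,t)^{1+\kappa}$;
\item[\textbf{C2}] $\Theta(t,\cdot)$, $\Sigma(t,\cdot)$ and their derivatives up to order $m$ are bounded in norm by $K$;
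\item[\textbf{C3}] $\Sigma\Sigma^{T}\ge K^{-2}\,\mathrm{Id}$ and $|\Theta(t,a)-\Theta(t,a')|\ge K^{-1}|a-a'|$.
\end{enumerate}
We call $\Theta$ \emph{controlled} if it belongs to one of these sets. Condition \textbf{C1} is Gubinelli's \cite{Gub}. The basic example is $\Theta(t,a)=u(t)+a$, for which $\Theta(T\times A)=u(T)+A$. No measurability in $\omega$ is required of $\Theta$.

\begin{theorem}\label{main}
Assume \textbf{G}. Fix $T,Y,\kappa,K$ and $\varepsilon>0$. There is $C<\infty$ with the following property. For each compact $A\subset Y$ there is an event of probability at least $1-\varepsilon$ on which
\[
C^{-1}\Cp_{d-Q}(A)\le|\Theta(T\times A)|\le C\,\Cp_{d-Q}(A)\qquad\text{for all }\Theta\in\mathscr C_V(\kappa,K).
\]
\end{theorem}

Letting $\varepsilon\to0$ and using countably many $T,Y,\kappa,K$, we obtain a dichotomy.

\begin{corollary}\label{dich}
Assume \textbf{G} and fix a compact $A\subset\R^d$. Almost surely, for all $T$ and $Y$ with rational vertices and all controlled $\Theta$ on $T\times Y$,
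\[
|\Theta(T\times(A\cap Y))|>0\iff\Cp_{d-Q}(A\cap Y)>0 .
\]
\end{corollary}

\begin{remark}
(a) For a Brownian motion $B$, the corollary says that a.s., for every function $F$ that is H\"older continuous of order above $\frac12$, the set $(B+F)([0,1])+A$ has positive volume exactly when $\Cp_{d-2}(A)>0$. Here $F$ may be chosen after seeing $B$. One deterministic $F$ is covered by Peres and Sousi \cite{PS}.

(b) The exponent in \textbf{C1} cannot be taken below $1$. The map $\Theta(t,a)=a$ would then qualify, and the lower bound would fail. For rough drifts the upper bound fails too \cite{APV}.

(c) The exceptional event depends on $A$. We do not claim uniformity in $A$.
\end{remark}

We next turn to the probability of hitting a given set. Suppose that $V$ lies in the first chaos of an isonormal process $W$ over a separable Hilbert space. We use the notation $\mathbb D^\infty$ and $\|\cdot\|_{k,p}$ of \cite{Nua}, and write $\gamma_F$ for the Malliavin matrix of $F$. Consider continuous random fields $u:T\to\R^d$ and $\Sigma:T\to\R^{d\times n}$ such that, for some $\kappa>0$ and all $k,p$:
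\begin{enumerate}
\item[\textbf{M1}] the entries of $u$ and $\Sigma$ lie in $\mathbb D^\infty$ and are $\kappa$-H\"older in $t$ for $\|\cdot\|_{k,p}$;
\item[\textbf{M2}] $\|u(t)-u(s)-\Sigma(s)(V(t)-V(s))\|_{L^p}\le C_p\Delta(s,t)^{1+\kappa}$;
\item[\textbf{M3}] $(\det\gamma_{u(t)})^{-1}$ and $(\det\Sigma(t)\Sigma(t)^T)^{-1}$ are bounded in $L^p$, uniformly in $t$.
\end{enumerate}

\begin{theorem}\label{polar}
Assume \textbf{G} and \textbf{M1}--\textbf{M3}. There is a deterministic open set $\mathcal O$ such that $u(T)\subset\mathcal O$ a.s.\ and, for every compact $A$,
\[
\PP\{u(T)\cap A\ne\emptyset\}>0\iff\Cp_{d-Q}(A\cap\mathcal O)>0 .
\]
In particular, sets of zero capacity are polar, and so are all points when $d=Q$.
\end{theorem}

This statement involves no equation, filtration or two-point density. It is qualitative: we do not bound the hitting probability by the capacity.

\begin{corollary}\label{cor:she}
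For the solution of \eqref{she} on $I\times J$, a compact set $A$ is polar if and only if $\Cp_{d-Q}(A)=0$. The same holds on $\{t\}\times J$ with $Q=\frac2{\alpha-1}$, and on $I\times\{x\}$ with $Q=\frac{2\alpha}{\alpha-1}$.
\end{corollary}

Since Theorem \ref{main} needs no moments, it also applies to equations that are solved pathwise. Consider, on the circle $\R/\mathbb Z$, the singular system
\begin{equation}\label{kpz}
\partial_tu^i=\partial_x^2u^i+\sum_{j,k}\Gamma^i_{jk}(u)\,\partial_xu^j\partial_xu^k+b^i(u)+\sum_{l=1}^n\sigma^i_l(u)\dot W^l .
\end{equation}
The coefficients are smooth, $\sigma$ has rank $d$ everywhere, and the initial condition is H\"older continuous. Let $u$ be the renormalized solution \cite{Hai,BGHZ} and $\tau$ its explosion time.

\begin{theorem}\label{th:kpz}
Fix a compact set $A$ and a rectangle $I\times J$ as above.
\begin{enumerate}
\item[(a)] Almost surely, for all coefficients and initial conditions with $\tau>\max I$, we have $|u(I\times J)+A|>0$ if and only if $\Cp_{d-6}(A)>0$.
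\item[(b)] Suppose that $\Gamma,b,\sigma$ are constant (coupled KPZ equations), that the initial condition is deterministic, and that $\PP\{\tau>\max I\}>0$. Then $\PP\{\tau>\max I,\ u(I\times J)\cap A\neq\emptyset\}>0$ if and only if $\Cp_{d-6}(A)>0$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{th:flow}
Let $V$ be a fractional Brownian motion in $\R^n$ of index $H$, and fix a compact $A\subset\R^d$. Almost surely, the following holds. Let $\mathbf V$ be any weak geometric $h$-H\"older rough path over $V$, with $H/2<h<H$. Let $\sigma,b\in C_b^\infty$, with $\sigma$ of rank $d$ everywhere. Then the set of initial points from which the solution of $dy=\sigma(y)\,d\mathbf V+b(y)\,dt$ visits $A$ during $[0,1]$ has positive volume if and only if $\Cp_{d-1/H}(A)>0$.
\end{theorem}

The main work is the upper bound in Theorem \ref{main}. A set of zero capacity may have non-$\sigma$-finite $\mathscr H_{d-Q}$ measure. Its image is small because pieces of the image overlap, at infinitely many scales, and an anticipating $\Theta$ could try to pull these pieces apart. We group the scales into blocks. Within a block, $\Theta$ is determined by a piecewise affine approximation. There are few such approximations compared with the number of independent local modes of $V$, so these modes can be resampled for all $\Theta$ at once. The overlaps within the block are then estimated by a Gaussian computation (Proposition \ref{overlap}). Finally, Jensen's inequality passes the result to the next block in a form that no longer depends on $\Sigma$ (Proposition \ref{block}).

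Several ideas are borrowed. The recursion in Proposition \ref{overlap} is the conductance recursion of Lyons \cite{Lyo} for percolation on trees. Playing metric entropy against concentration to obtain path-by-path statements goes back to Davie \cite{Dav}; see \cite{CG,RT} for occupation measures of perturbed paths. The reduction to finitely many Cameron--Martin directions is in the spirit of Bouleau and Hirsch \cite{BH}. Local linearizations of \eqref{she} appear in \cite{FKM,HP,DNP}.

\section{Elements of Gaussian analysis}\label{sec:gauss}

In Sections \ref{sec:gauss}--\ref{sec:unif} we assume \textbf{G} and write $\beta=d-Q$. After affine changes of coordinates, $T=[0,1]^N$ and $Y=[0,1]^d$. Only the increments of $V$ will matter.

Let $\ell\ge1$ be an integer, fixed below, and $r_k=2^{-\ell k}$. A \emph{cell} of level $k\ge0$ is a closed box $P\subset T$ of the grid with sides $2^{-\lceil \ell k/H_i\rceil}$. It has volume $\asymp r_k^Q$ and $\Delta$-diameter $\asymp r_k$, and $t_P$ denotes its lowest corner. By scaling, $\Var(V_1(t)-V_1(s))\asymp\Delta(s,t)^2$. Dudley's bound and Gaussian concentration therefore give
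\begin{equation}\label{osc}
\PP\{\osc_PV>y\,r_k\}\le Ce^{-cy^2}.
\end{equation}

A continuous centered Gaussian field with i.i.d.\ components is \emph{comparable} to $V$ if the variance of each linear combination of its increments is between $\frac12$ and $1$ times the same variance for $V$. Such a field also satisfies \eqref{osc}. The next two lemmas are proved in the Appendix. Their constants $c_0$, $C$ and $\delta\in\,]0,1[$ do not depend on $k$ or $\ell$.

\begin{lemma}\label{split}
Fix a level $k$. On an extension of the probability space, the increments of $V$ can be written in each of the following ways. In both, $V^0$ is comparable to $V$, and the $\xi$'s are independent standard Gaussian vectors of $\R^n$, independent of $V^0$.
\begin{enumerate}
\item[(a)] $V=V^0+\sum_P\psi_P\xi_P$, the sum being over the cells of level $k$. The function $\psi_P$ is deterministic and vanishes off the interior of $P$. Moreover $0\le\psi_P\le r_k$, and
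\begin{equation}\label{psi}
|\{t\in P:\psi_P(t)\le y\,r_k\}|\le Cy^\delta|P|,\qquad y>0 .
\end{equation}
\item[(b)] $V=V^0+\psi\xi$, where $\psi$ equals $c_0r_k$ on a prescribed cell of level $k$ and vanishes on all cells of level $k$ disjoint from it.
\end{enumerate}
\end{lemma}

We write $\E^0$ for integration over the $\xi$'s with $V^0$ fixed. Countably many such decompositions will be used, all on one product extension. This is harmless, because an event of the extension can be replaced by the set where its section has positive measure.

\begin{lemma}\label{dec}
Let $V^0$ be comparable to $V$. Let $P_1,\dots,P_j$ be distinct cells of one level, and let $F_i$ be a square-integrable function of the increments of $V^0$ on $P_i$. Then
\begin{equation}\label{var}
\Var\sum_iF_i\le Cj^{1-\delta}\sum_i\Var F_i .
\end{equation}
If $0\le F_i\le1$ for all $i$, then for $y>0$,
\begin{equation}\label{hoef}
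\PP\Big\{\sum_i(F_i-\E F_i)>jy\Big\}\le\exp(-j^\delta y^2/C).
\end{equation}
\end{lemma}

We now fix $\ell$ so large that the number $j$ of children of any cell satisfies $j\ge2^{N+9}$ and $Cj^{-\delta}\le\frac1{16}$, with $C$ as in \eqref{var}.

Given $e\in\{0,1\}^d$, a \emph{cube} of level $k$ is a set $\frac e3+r_k(i+[0,1[^d)$ with $i\in\mathbb Z^d$. The cube of level $k$ containing $a$ is $q_k(a)=q_k^e(a)$. In each coordinate the two grids are $r_k/3$ apart, so two points at distance less than $r_k/3$ share a cube of level $k$ for some $e$. Hence, for $a,a'\in Y$,
\begin{equation}\label{kernel}
\mathrm K_\beta(|a-a'|)\asymp1+\sum_e\sum_{k\ge0}r_k^{-\beta}\,1_{\{a'\in q_k^e(a)\}} .
\end{equation}
Except in Section \ref{sec:upper}, $e$ is fixed.

\section{Gaussian estimates on a single cell}\label{sec:cell}

Set
\[
\phi(y)=1-e^{-y},\qquad\bar\phi=\phi\wedge\tfrac12,\qquad y\in[0,\infty].
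\]
Both functions are non-decreasing, concave, subadditive and $1$-Lipschitz. Fix a smooth even probability density $p$ supported in the unit ball of $\R^d$, and let $p_r=r^{-d}p(\cdot/r)$.

In this section, $\Sigma\in\R^{d\times n}$ and $B\in\R^{d\times d}$ are deterministic, with $d$ singular values in $[\frac1{2K},2K]$. We fix levels $k_2<k_3$ and write $\rho=r_{k_2}$, $r=r_{k_3}$. Constants do not depend on these matrices or levels. For a cube $q$, $r_q$ is its side length.

Suppose that to each cube $q$ of level $k_3$ is attached a Borel function $w_q:\R^d\to[0,\infty]$ that vanishes outside the $4r$-neighborhood of $Bq$. For a larger cube, let $w_q$ be the sum over its descendants of level $k_3$. Put
\[
v(P,q)=\int_{\R^d}\phi\Big(\int_Pw_q(z-\Sigma V(t))\,dt\Big)dz .
\]
This is a function of the increments of $V$ on $P$.

\begin{prop}\label{overlap}
There is $C_0<\infty$ with the following property. Let $P_*$ be a cell and $q_*$ a cube, both of level $k_2$. Choose numbers $y(q)\ge0$ for the cubes $q\subset q_*$ of levels $k_2\le k<k_3$. For $q\subset q_*$ of level $k_3$, let $h(q)$ be the sum of these numbers over the ancestors of $q$. Then, with $0\cdot\infty=0$,
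\[
\frac{\E\,v(P_*,q_*)}{|P_*|}\le C_0\sum_qr_q^\beta\,y(q)^2+\sum_{q\subset q_*\text{ of level }k_3}(1-h(q))_+^2\int w_q .
\]
\end{prop}

\begin{proof}
Define $\mathcal C(q)=\int w_q$ at level $k_3$. For a cube $q$ of level $k<k_3$, let $S(q)$ be the sum of $\mathcal C$ over its children, and define
\[
\frac1{\mathcal C(q)}=\frac1{S(q)}+\frac1{C_0r_k^\beta}.
\]
By the Cauchy--Schwarz inequality, $\mathcal C(q)z^2\le C_0r_k^\beta y^2+S(q)(z-y)_+^2$ for all $y,z\ge0$. Iterating from $z=1$ shows that $\mathcal C(q_*)$ is at most the right-hand side of the asserted inequality. So it suffices to prove, for $C_0$ large, that whenever $P$ and $q$ have the same level $k$, the variable $X=v(P,q)/|P|$ satisfies
\begin{equation}\label{ind}
\E X\le\mathcal C(q),\qquad\|X\|_2\le4\,\mathcal C(q).
\end{equation}
At level $k_3$ this follows from $\phi(y)\le y$. Assume it at level $k+1$, and write $S=S(q)$.

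\textbf{Case 1}: $S\ge C_0r_k^\beta$. Then $\mathcal C(q)\ge C_0r_k^\beta/2$. The integrand in $v(P,q)$ is at most $1$ and vanishes outside a ball of radius $C(r_k+\osc_PV)$. By \eqref{osc}, $\|X\|_2\le Cr_k^\beta$. This gives \eqref{ind} if $C_0$ is large.

\textbf{Case 2}: $S<C_0r_k^\beta$. Then
\begin{equation}\label{Clow}
\mathcal C(q)\ge S/2,\qquad\mathcal C(q)\ge S-S^2/(C_0r_k^\beta).
\end{equation}
Let $P_1,\dots,P_j$ be the children of $P$ and $Z_i=v(P_i,q)/|P_i|$. The $Z_i$ have the same law. By subadditivity of $\phi$ and the induction hypothesis,
\[
X\le\frac1j\sum_iZ_i,\qquad\E Z_i\le S,\qquad\|Z_i\|_2\le4S .
\]
By \eqref{var} and the choice of $\ell$, $\|X\|_2\le2S\le4\,\mathcal C(q)$. If $\E Z_1\le S/2$, the bound on $\E X$ holds as well.

Suppose that $\E Z_1>S/2$. The Paley--Zygmund inequality gives $\PP\{Z_i\ge S/4\}\ge2^{-8}$. There are $2^9$ pairwise disjoint children. By Bonferroni's inequality, two of them, say $P_1$ and $P_2$, satisfy
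\begin{equation}\label{two}
\PP\{Z_1\wedge Z_2\ge S/4\}\ge2^{-17}.
\end{equation}
Let $f_i(z)$ be the integrand in $v(P_i,q)$. Since $\phi(y+y')=\phi(y)+\phi(y')-\phi(y)\phi(y')$,
\[
v(P,q)\le\sum_iv(P_i,q)-\int f_1f_2 .
\]

Apply Lemma \ref{split}(b) to $P_1$. Then $Z_1$, $Z_2$ and $f_2$ are functions of $V^0$, and $f_1=f_1^0(\cdot-c_0r_{k+1}\Sigma\xi)$, where $f_1^0$ is defined with $V^0$ in place of $V$. By \eqref{osc}, with probability at least $2^{-18}$ the event in \eqref{two} occurs and $\osc_PV^0\le Cr_k$. In that case $f_1^0$ and $f_2$ vanish outside a common ball of radius $C'r_k$. The density of $c_0r_{k+1}\Sigma\xi$ is at least $cr_k^{-d}$ on the centered ball of radius $2C'r_k$. Thus, on this event,
\[
\E^0\int f_1f_2\ge cr_k^{-d}\,v(P_1,q)\,v(P_2,q)\ge c'r_k^{2Q-d}S^2 .
\]
It follows that $\E X\le S-c''r_k^{-\beta}S^2$. By \eqref{Clow}, this is at most $\mathcal C(q)$ once $C_0\ge1/c''$.
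\end{proof}

For a finite measure $\lambda$ on $\R^d$, let $\|\lambda\|$ be its mass, and put $e_k(\lambda)=r_k^{-\beta}\sum_q\lambda(q)^2$, the sum being over the cubes of level $k$.

\begin{lemma}\label{energy}
Let $P$ be a cell of level $k_2$, and use Lemma \ref{split}(a) at this level. The function $g(z)=\int_P\int p_r(z-\Sigma V(t)-Ba)\,\lambda(da)\,dt$ satisfies
\[
\E\int g^2\le C|P|\sum_{k_2\le k<k_3}e_k(\lambda),\qquad
\E\int(\E^0g)^2\le C|P|\sum_{k_2\le k<k_3}(r_k/\rho)^\delta e_k(\lambda).
\]
\end{lemma}

\begin{proof}
Both left-hand sides have the form
\[
\iint_{P^2}ds\,dt\iint\lambda(da)\lambda(da')\,\E\big[(p_r*p_r)\big(\Sigma(V(t)-V'(s))+B(a-a')\big)\big].
\]
In the first, $V'=V$. In the second, $V'$ is obtained from $V$ by resampling $\xi_P$. The coordinates of $V(t)-V'(s)$ are i.i.d.\ with a variance $\varsigma^2\le C\rho^2$. In the first case $\varsigma^2=\Var(V_1(t)-V_1(s))$, and in the second $\varsigma^2=\Var(V_1(t)-V_1(s))+2\psi_P(s)\psi_P(t)$.

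Assign to $(s,t)$ a level $k\in[k_2,k_3[$ with $r_k\asymp\varsigma\vee r$. The expectation is at most $Cr_k^{-d}e^{-c|a-a'|/r_k}$. By the Cauchy--Schwarz inequality, its integral in $(a,a')$ is at most $Cr_k^{-Q}e_k(\lambda)$. Pairs of level $k$ satisfy $\Delta(s,t)\le Cr_k$, so they have measure at most $C|P|r_k^Q$. In the second case they also satisfy $\psi_P(s)\wedge\psi_P(t)\le Cr_k$, and \eqref{psi} gives the extra factor $(r_k/\rho)^\delta$.
\end{proof}

\section{Uniform bounds for controlled maps}\label{sec:unif}

This section proves Theorem \ref{main}. Throughout, $\Theta$ ranges over $\mathscr C_V(\kappa,K)$. For a measure $\lambda$ on $Y$, we write $\Theta[\lambda]$ for the image of $dt\,\lambda(da)$ under $\Theta$.

\subsection{Technical lemmas}

Set
\[
\eta=\frac\kappa4,\qquad\gamma=\frac{\eta\delta}8,\qquad\zeta=\frac\gamma{2(d+Q)},\qquad\Lambda=1+2\eta+\zeta .
\]
A large real number $x$ determines a \emph{block} of four levels,
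\[
k_0=\lfloor x\rfloor,\quad k_1=\lfloor(1+\eta)x\rfloor,\quad k_2=\lfloor(1+2\eta)x\rfloor,\quad k_3=\lfloor\Lambda x\rfloor,
\]
with scales $R_0=r_{k_0}$, $R=r_{k_1}$, $\rho=r_{k_2}$ and $r=r_{k_3}$. These satisfy
\begin{equation}\label{scales}
R/R_0\asymp\rho/R\asymp R_0^\eta,\qquad r/\rho\asymp R_0^\zeta,\qquad R^{1+\kappa}/r\le CR_0^{2\eta}.
\end{equation}
Below, $P_0$ is a cell of level $k_1$ and $P$ is a cell of level $k_2$. The letter $q_0$ denotes a cube of level $k_1$ that meets $Y$, with a chosen point $a_{q_0}\in q_0\cap Y$. We use Lemma \ref{split}(a) at level $k_2$. Note that $V=V^0$ at the points $t_P$ and $t_{P_0}$.

Fix a finite measure $\mu$ on $Y$. A quantity is \emph{negligible} if its absolute value is at most $Ce^{-cx}\|\mu\|$. An event is \emph{overwhelming} if its probability is at least $1-Ce^{-x}$. Here $c$ and $C$ do not depend on $x$, $\mu$ or $\Theta$. By \eqref{osc}, the event
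\[
\Omega_x=\{\osc_{P_0}V\le xR\text{ for all }P_0,\ \osc_PV\le x\rho\text{ for all }P\}
\]
is overwhelming.

A \emph{frame} $\ff$ assigns to each pair $(P_0,q_0)$ a point $z_0\in\R^d$ and matrices $\Sigma,B$ as in Section \ref{sec:cell}, all with entries in $R^2\mathbb Z$. On $P_0\times q_0$ it defines the map
\[
\Theta_\ff(t,a)=z_0+\Sigma(V(t)-V(t_{P_0}))+B(a-a_{q_0}).
\]

\begin{lemma}\label{frames}
There is a deterministic set $\mathfrak F$ of frames, with $\log\#\mathfrak F\le CR^{-Q}R_0^{-\eta/2}$, such that on $\Omega_x$ every $\Theta$ has a frame $\ff\in\mathfrak F$ with
\begin{equation}\label{approx}
|\Theta-\Theta_\ff|\le CR^{1+\kappa}\qquad\text{on each }P_0\times(q_0\cap Y).
\end{equation}
\end{lemma}

\begin{proof}
For each $P_0$, the function $(\Theta,\Sigma,\partial_a\Theta)(t_{P_0},\cdot)$ lies in a fixed ball of $C^{m-1}(Y)$. By the Kolmogorov--Tikhomirov theorem \cite{KT}, this ball has an $R^2$-net in the uniform norm whose cardinality has logarithm at most $CR^{-2d/(m-1)}\le CR_0^{-\eta/2}$. Choose an element of the net for each $P_0$, evaluate it at the points $a_{q_0}$, and round. Let $\mathfrak F$ consist of the outcomes that are frames. By \textbf{C1}--\textbf{C3} and Taylor's formula, each $\Theta$ yields a frame with error at most $C(R^{1+\kappa}+xR^2)$.
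\end{proof}

Suppose that for each $q_0$ and $B$ we are given a deterministic function $w:\R^d\to[0,\infty]$ that vanishes outside the $4\rho$-neighborhood of $Bq_0$. For a frame and $P\subset P_0$, put
\begin{equation}\label{gdef}
g_{P,q_0}(z)=1_{\{\osc_PV\le x\rho\}}\int_Pw\big(z-\Theta_\ff(t,a_{q_0})+Ba_{q_0}\big)dt,\qquad g_P=\sum_{q_0}g_{P,q_0}.
\end{equation}
Given the frame and $V^0$, the function $g_P$ depends only on $\xi_P$. Whatever the value of $\xi_P$, the function $g_{P,q_0}$ vanishes outside the ball $\mathsf B_{P,q_0}$ with center $\Theta_\ff(t_P,a_{q_0})$ and radius $CR$. This ball is determined by the frame and $V^0$. If $\ff$ satisfies \eqref{approx} for some $\Theta$, then by \textbf{C3},
\begin{equation}\label{bo}
\sum_{q_0}1_{\mathsf B_{P,q_0}}\le C\qquad\text{for every }P .
\end{equation}
The operator $\E^0$ is always applied with the frame held fixed.

\begin{lemma}\label{conc}
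Let $L=x^{C'}(\rho/r)^{d+Q}$, where $C'$ is a constant.
\begin{enumerate}
\item[(a)] Suppose that $\int(g_{P,q_0}\wedge1)\le L|P|\mu(q_0)$ for all paths and frames. For each frame, let $\chi\ge0$ be a deterministic integrable function. Let $\Psi$ be $\phi$ or $\bar\phi$, and $\mathcal J=\int\Psi(\chi+\sum_Pg_P)$. On an overwhelming event, $\mathcal J-\E^0\mathcal J$ is negligible for all $\ff\in\mathfrak F$.
\item[(b)] For each $(P,q_0,\Sigma,B)$, let $F_P\in[0,L|P|\mu(q_0)]$ be a function of the increments of $V^0$ on $P$. On an overwhelming event, for all $(P_0,q_0,\Sigma,B)$ occurring in frames,
\[
\sum_{P\subset P_0}(F_P-\E F_P)\le R_0^\gamma L|P_0|\mu(q_0).
\]
The sum of the right-hand side over $(P_0,q_0)$ is negligible.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{scales}, $R_0^\gamma L\le Cx^{C'}R_0^{\gamma/2}$. Hence $R_0^\gamma L\|\mu\|$ is negligible.

(a) We have $0\le\Psi(y+y')-\Psi(y)\le y'\wedge1$. Changing one $\xi_P$ therefore changes $\mathcal J$ by at most $L|P|\,\|\mu\|$. There are $1/|P|$ cells. The bounded differences inequality \cite{McD}, applied given $V^0$, yields
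\[
\PP\{|\mathcal J-\E^0\mathcal J|>R_0^\gamma L\|\mu\|\}\le2\exp(-2R_0^{2\gamma}/|P|)\le2\exp(-cR^{-Q}R_0^{-3\eta/4}).
\]
Now sum over $\mathfrak F$ and use Lemma \ref{frames}.

(b) The cell $P_0$ contains at least $cR_0^{-\eta}$ cells $P$. By \eqref{hoef}, each inequality fails with probability at most $\exp(-cR_0^{-6\gamma})$. There are at most $R^{-C}$ of them.
\end{proof}

\subsection{Study of one block of scales}

Assume that $\beta\ge0$. Fix $\iota\in[0,1[$ and consider the blocks $x_j=\Lambda^{j+\iota}$ for $j\ge j_0$, where $j_0$ is large. Let $s_j=r_{\lfloor x_j\rfloor}$. Thus block $j$ has $R_0=s_j$ and $r=s_{j+1}$. Put $\theta_k(a)=r_k^{-\beta}\mu(q_k(a))$ and, with the levels of block $j$,
\[
U_j=\sum_{k_2\le k<k_3}\theta_k,\qquad W_j=\sum_{k_2\le k<k_3}(r_k/\rho)^\delta\theta_k .
\]
The function $U_j$ measures the overlap gained in the block, and $W_j$ the cost of resampling.

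Let $\epsilon=1/(12C_0)$. Let $C_1$ be the constant in \eqref{loss} below, which does not depend on the weights we now define. Starting from a constant $M_{j_0}=M_*>0$, set
\begin{equation}\label{weights}
h_j=(\epsilon M_jU_j)\wedge1,\qquad M_{j+1}=M_j\,\frac{1+h_j/2}{1+2C_1M_jW_j}\,1_{\{h_j<1\}} .
\end{equation}
These are deterministic functions of $a$. In block $j$, the function $M_j$ is constant on cubes of level $k_0$, while $h_j$ and $M_{j+1}$ are constant on cubes of level $k_3-1$. Since $M_{j+1}\le\frac32M_j$, we have $M_{j+1}\le x_j^C$.

Let $S_j=\{a\in Y:h_j(a)=1\}$ and $S_{<j}=\bigcup_{j_0\le i<j}S_i$. Let $D_j$ be the open $3s_j$-neighborhood of $\Theta(T\times S_{<j})$, and define
\[
\Phi_j(\Theta)=\int\bar\phi\big(p_{s_j}*\Theta[M_j\mu]+1_{D_j}\big)\,dz .
\]

\begin{prop}\label{block}
On an overwhelming event (for $x=x_j$), the quantity $(\Phi_{j+1}(\Theta)-\Phi_j(\Theta))_+$ is negligible for all $\Theta$.
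\end{prop}

\begin{proof}
We work on $\Omega_x$ and on the events of Lemma \ref{conc} for the functions defined below. Let $\ff$ be the frame of $\Theta$.

\emph{Step 1: replacing $\Theta$ by its frame.} Define $g'_{P,q_0}$ by \eqref{gdef} with
\[
w=\int_{q_0}p_r(\cdot-Ba)\,M_{j+1}(a)\,\mu(da).
\]
Define $g''_{P,q_0}$ by \eqref{gdef} with $w=\infty$ on the open $4r$-neighborhood of $B(S_j\cap q_0)$ and $w=0$ elsewhere. Put $g_{P,q_0}=g'_{P,q_0}+g''_{P,q_0}$. By continuity of $V$, on $\Omega_x$ the function $g''_{P,q_0}$ is infinite on the $4r$-neighborhood of $\Theta_\ff(P\times(S_j\cap q_0))$.

Let $\chi$ be the indicator of the $R_0$-neighborhood of the points $z_0(P_0,q_0)$ for which $q_0$ meets $S_{<j}$. The set $\Theta(P_0\times(q_0\cap Y))$ lies within $CxR=o(R_0)$ of $z_0$. Together with \eqref{approx} and \eqref{scales}, this gives
\begin{equation}\label{chi}
1_{D_{j+1}}\le\chi+\sum_{P,q_0}g''_{P,q_0},\qquad p_{R_0}*\chi\le1_{D_j}.
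\end{equation}
Also, $p_r*\Theta[M_{j+1}\mu]$ and $\sum g'_{P,q_0}$ differ in $L^1$ by at most $x^C(R^{1+\kappa}/r)\|\mu\|$. Hence, up to a negligible term,
\[
\Phi_{j+1}(\Theta)\le\mathcal J:=\int\bar\phi\Big(\chi+\sum_Pg_P\Big).
\]

\emph{Step 2: resampling.} For all paths and frames,
\begin{equation}\label{apriori}
\int g'_{P,q_0}+|\{g''_{P,q_0}>0\}|\le x^C(\rho/r)^\beta|P|\mu(q_0),\qquad\sup g'_{P,q_0}\le C(\rho/r)^Q .
\end{equation}
The bound on $\int g'$ is clear. If a cube $q$ of level $k_2$ meets $S_j$, then $1\le x^Cr^{-\beta}\mu(q)$ by the definition of $h_j$. So $q_0$ contains at most $x^Cr^{-\beta}\mu(q_0)$ such cubes. Each contributes a volume at most $C(x\rho)^d$ to $\{g''>0\}$. Finally, every cube $q$ of level $k_3-1$ satisfies $\int_qM_{j+1}\,d\mu\le Cr^\beta$, because $M_{j+1}$ vanishes unless $\epsilon M_j\theta_{k_3-1}<1$. This gives $g'\le C|P|r^{-d}r^\beta$.

By Lemma \ref{conc}(a), we may replace $\mathcal J$ by $\E^0\mathcal J$. Let $\pi_P=\E^0\phi(g_P)$. The $g_P$ are independent given $V^0$, so
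\[
\E^0\bar\phi\Big(\chi+\sum_Pg_P\Big)\le\frac12\wedge\Big(1-e^{-\chi}\prod_P(1-\pi_P)\Big)\le\bar\phi\Big(\chi+\sum_P(\pi_P+\pi_P^2)\Big).
\]
For the second inequality, note that $1-\pi\ge e^{-\pi-\pi^2}$ when $\pi\le\frac12$. If some $\pi_P>\frac12$, then the right-hand side equals $\frac12$, since $\frac34>\log2$.

We have $\pi_P\le\sum_{q_0}\E^0g'_{P,q_0}+\E^0\phi(\sum_{q_0}g''_{P,q_0})$, and the last term is at most $1$. By subadditivity and \eqref{bo}, $\pi_P+\pi_P^2\le\sum_{q_0}G_{P,q_0}$, where
\[
G_{P,q_0}=\E^0\phi(g_{P,q_0})+2\,\E^0\phi(g''_{P,q_0})+C(\E^0g'_{P,q_0})^2 .
\]
Therefore, up to a negligible term,
\begin{equation}\label{afterres}
\Phi_{j+1}(\Theta)\le\int\bar\phi\Big(\chi+\sum_{P,q_0}G_{P,q_0}\Big).
\end{equation}

\emph{Step 3: the mass of $G_{P,q_0}$.} Fix $q_0$, $\Sigma$ and $B$, and let $M$ be the value of $M_j$ on $q_0$. By translation invariance, $F_P=\int G_{P,q_0}$ does not depend on $z_0$, and it is a function of the increments of $V^0$ on $P$. We claim that
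\begin{equation}\label{mass}
\E F_P\le M|P|\mu(q_0).
\end{equation}
To prove this, we may drop the indicator in \eqref{gdef}.

Apply Proposition \ref{overlap} to each cube of level $k_2$ in $q_0$. For $q=q_k(a)$, take
\[
y(q)=1\wedge\Big(\epsilon M\sum_{k_2\le i\le k}\theta_i(a)\Big)-1\wedge\Big(\epsilon M\sum_{k_2\le i<k}\theta_i(a)\Big).
\]
Then $h=h_j$ and $r_q^\beta y(q)\le\epsilon M\mu(q)$. Hence $\sum r_q^\beta y(q)^2\le\epsilon M\int_{q_0}h_j\,d\mu$. The infinite functions $w_q$ are attached only to cubes with $h(q)=1$. By subadditivity of $\phi$,
\begin{align*}
\E\int\phi(g_{P,q_0})&\le|P|\int_{q_0}\big[C_0\epsilon Mh_j+(1-h_j)M_{j+1}\big]d\mu,\\
\E\int\phi(g''_{P,q_0})&\le|P|\int_{q_0}C_0\epsilon Mh_j\,d\mu .
\end{align*}
Next apply Lemma \ref{energy} to $\lambda=1_{q_0}M_{j+1}\mu$. Using only that $M_{j+1}\le\frac32M$, we get $e_k(\lambda)\le\frac32M\int\theta_k\,d\lambda$. Thus
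\begin{equation}\label{loss}
C\,\E\int(\E^0g'_{P,q_0})^2\le|P|\int_{q_0}C_1MW_j\,M_{j+1}\,d\mu .
\end{equation}

Write $h=h_j$ and $y=C_1MW_j$. Where $h<1$, \eqref{weights} gives
\[
M_{j+1}(1-h+y)=M\Big(1+\frac h2\Big)\frac{1-h+y}{1+2y}\le M\Big(1+\frac h2\Big)\max\Big(1-h,\frac12\Big)\le M\Big(1-\frac h4\Big).
\]
Where $h=1$, the left-hand side vanishes. Since $3C_0\epsilon=\frac14$, this proves \eqref{mass}.

By \eqref{apriori}, Lemma \ref{conc}(b) applies to $F_P$. So the function $G_{P_0,q_0}=\sum_{P\subset P_0}G_{P,q_0}$ has mass at most $M|P_0|\mu(q_0)$, up to errors whose sum is negligible.

\emph{Step 4: smoothing.} For any $F\ge0$, Jensen's inequality gives $\int\bar\phi(F)\le\int\bar\phi(p_{R_0}*F)$. Apply this to \eqref{afterres} and use \eqref{chi}. Up to a negligible term,
\[
\Phi_{j+1}(\Theta)\le\int\bar\phi\Big(1_{D_j}+\sum_{P_0,q_0}p_{R_0}*G_{P_0,q_0}\Big).
\]
The part of $\Theta[M_j\mu]$ that comes from $P_0\times q_0$ has mass $M|P_0|\mu(q_0)$. Both this part and $G_{P_0,q_0}$ are carried by the ball of radius $CxR$ around $z_0$. For any measure $\nu$ on that ball,
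\[
\big\|p_{R_0}*\nu-\|\nu\|\,p_{R_0}(\cdot-z_0)\big\|_{L^1}\le Cx(R/R_0)\|\nu\| .
\]
By Step 3, the positive part of $\sum p_{R_0}*G_{P_0,q_0}-p_{R_0}*\Theta[M_j\mu]$ therefore has negligible integral. Since $\bar\phi$ is non-decreasing and $1$-Lipschitz, the proposition follows.
\end{proof}

\subsection{Proof of Theorem \ref{main}: upper bound}\label{sec:upper}

By \textbf{C2}, $|\Theta(T\times Y)|\le C$. This settles the case $\beta<0$, so assume that $\beta\ge0$ and $A\ne\emptyset$.

Let $\nu_i$ be a probability measure on $A$ that minimizes the energy for the continuous kernel $\mathrm K_\beta\wedge i$, and let $I_i$ be its energy. By weak compactness, $I_i\uparrow1/\Cp_\beta(A)$. Perturbing $\nu_i$ toward a Dirac mass shows that its potential is at least $I_i$ at every point of $A$. So $\mu=\nu_i/I_i$ satisfies
\begin{equation}\label{pot}
\int\mathrm K_\beta(|a-a'|)\,\mu(da')\ge1\qquad\text{for all }a\in A .
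\end{equation}
It suffices to show that, for any such $\mu$, with probability at least $1-\varepsilon$ we have $|\Theta(T\times A)|\le C\|\mu\|$ for all $\Theta$. Indeed, we can then take the upper limit of these events as $i\to\infty$. We may assume that $\|\mu\|$ is smaller than a constant of our choice.

We use the construction of the previous subsection for all $e\in\{0,1\}^d$ and all $\iota\in\{0,\frac1{m_0},\dots,\frac{m_0-1}{m_0}\}$. The constants $m_0$, $M_*$ and $j_0$ will be chosen in this order. We have $\Phi_{j_0}\le M_*\|\mu\|$ and $\Phi_j\ge\frac12|D_j|$. Sum Proposition \ref{block} over $j$. If $j_0$ is large, then with probability at least $1-\varepsilon$,
\begin{equation}\label{stopped}
\Big|\Theta\Big(T\times\bigcup_{j\ge j_0}S_j\Big)\Big|\le C\|\mu\|\qquad\text{for all }e,\ \iota\text{ and }\Theta .
\end{equation}
It remains to show that the sets $\bigcup_jS_j$ cover $A$ as $e$ and $\iota$ vary.

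Suppose that $a\in A$ lies in none of them, and evaluate all functions at $a$. Then $h_j=\epsilon M_jU_j<1$ for all $j$. Since $(1+h/2)^{-1}\le1-h/3$ on $[0,1]$, \eqref{weights} gives
\[
0<\frac1{M_{j+1}}\le\frac1{M_j}-\frac\epsilon3U_j+2C_1W_j .
\]
Fix $e$, and sum over $j_0\le j\le J$ and over $\iota$. Calling $[k_2,k_3[$ the \emph{window} of a block, we obtain
\begin{equation}\label{ck}
\sum_kc_k\theta_k\le\frac{m_0}{M_*},\qquad c_k=\sum\Big(\frac\epsilon3-2C_1r_{k-k_2}^\delta\Big).
\end{equation}
The last sum is over the blocks $x=\Lambda^{i/m_0}$, with $m_0j_0\le i<m_0(J+1)$, whose window contains $k$.

The window of $x$ contains $k$ exactly when $(1+2\eta)x<k+1\le\Lambda x$. We can therefore fix $m_0$ so that, as $i$ ranges over all integers, each $k$ lies in at least $6(2C_1+1)/\epsilon$ windows. If $j_0$ is large, consecutive values of $k_2$ are far apart. Then every term of $c_k$ is at least $\epsilon/6$, with one possible exception. The exceptional term is at least $-2C_1$, and it comes from the largest $i\in\mathbb Z$ whose window contains $k$.

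Let $k_*$ be so large that the windows containing any $k\ge k_*$ have $i\ge m_0j_0$. For $k\ge k_*$, if the exceptional term is present in $c_k$, then so are all the others. Hence $c_k\ge0$ for every $J$, and $c_k\ge1$ for large $J$. For $k<k_*$ we have $c_k\ge-2C_1$ and $\theta_k\le r_{k_*}^{-\beta}\|\mu\|$. Letting $J\to\infty$ in \eqref{ck} gives
\[
\sum_{k\ge0}\theta_k(a)\le m_0/M_*+C(j_0)\|\mu\|\qquad\text{for every }e .
\]
By \eqref{kernel} and \eqref{pot}, $1\le Cm_0/M_*+C'(j_0)\|\mu\|$. Choose $M_*=2Cm_0$, and then $j_0$. For small $\|\mu\|$ we have a contradiction. Thus the sets in \eqref{stopped} cover $A$. \qed

\subsection{Proof of Theorem \ref{main}: lower bound}

Now $\beta$ is arbitrary, and we may assume that $\Cp_\beta(A)>0$. Take a probability measure on $A$ with energy at most $2/\Cp_\beta(A)$. Restrict it to the set where its potential is at most $4/\Cp_\beta(A)$, and multiply it by $\epsilon_0\Cp_\beta(A)$, where $\epsilon_0\le1$ will be chosen last. By Markov's inequality and \eqref{kernel}, the resulting measure $\mu$ satisfies
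\begin{equation}\label{lowmu}
\|\mu\|\ge\tfrac12\epsilon_0\Cp_\beta(A),\qquad\mu(q)\le C\epsilon_0r_q^\beta\ \text{ for all cubes }q,\qquad\sum_ke_k(\mu)\le C\epsilon_0\|\mu\| .
\end{equation}

Put $\mathcal I(s)=\int\phi(p_s*\Theta[\mu])$. Consider a block $x$ and the intermediate scale $\tilde r=r_{\lfloor(\Lambda-\zeta/2)x\rfloor}$. We claim that on an overwhelming event, for all $\Theta$ and up to a negligible term,
\begin{equation}\label{lowstep}
|\mathcal I(r)-\mathcal I(\tilde r)|\le C\sum_{k_2\le k<k_3}e_k(\mu).
\end{equation}

Define $g_{P,q_0}$ by \eqref{gdef} with $w=\int_{q_0}p_r(\cdot-Ba)\,\mu(da)$, and define $\tilde g_{P,q_0}$ in the same way with $\tilde r$. Both have integral at most $|P|\mu(q_0)$. By \eqref{lowmu}, both are bounded by $C(\rho/r)^Q$. By \eqref{approx} and Lemma \ref{conc}(a), $\mathcal I(r)$ differs negligibly from $\int[1-\prod_P(1-\E^0\phi(g_P))]$, and similarly for $\tilde r$. Since $|\phi(y)-y|\le y^2$, the left-hand side of \eqref{lowstep} is, up to a negligible term, at most
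\begin{equation}\label{lowsum}
\sum_P\E^0\int(g_P^2+\tilde g_P^2)+\sum_P\|\E^0g_P-\E^0\tilde g_P\|_{L^1}.
\end{equation}
In the first sum, use \eqref{bo} to separate the cubes $q_0$. Then apply Lemma \ref{conc}(b) to $F_P=\E^0\int(g_{P,q_0}^2+\tilde g_{P,q_0}^2)$, and bound $\E F_P$ by Lemma \ref{energy}. This gives the right-hand side of \eqref{lowstep}.

In the second sum, removing the indicator from \eqref{gdef} costs at most
\[
2\|\mu\|\sum_P|P|\,\E^01_{\{\osc_PV>x\rho\}}.
\]
By \eqref{osc} and Markov's inequality, this is negligible on an overwhelming event. Without the indicator, $\E^0$ convolves the integrand at time $t$ with the density of $\psi_P(t)\Sigma\xi_P$. By \eqref{psi}, the remaining sum is at most
\[
C\|\mu\|\sum_P\int_P\Big(1\wedge\frac{\tilde r}{\psi_P(t)}\Big)dt\le C(\tilde r/\rho)^{\delta/2}\|\mu\| .
\]
This is negligible, and \eqref{lowstep} is proved.

Apply \eqref{lowstep} to the blocks $x_j=(\Lambda/(\Lambda-\zeta/2))^j$ for $j\ge j_0$. The scale $\tilde r$ of each block is the scale $r$ of the preceding one, and each level lies in a bounded number of windows. Choose $j_0$ so that the failure probabilities add up to at most $\varepsilon$ and the negligible terms add up to at most $\|\mu\|/4$. This choice does not depend on $\epsilon_0$.

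Let $s$ be the scale $\tilde r$ of the first block. Since $p_s*\Theta[\mu]\le C\epsilon_0s^{-d}$, we have $\mathcal I(s)\ge(1-C\epsilon_0s^{-d})\|\mu\|$. By \eqref{lowmu}, if $\epsilon_0$ is small then $\mathcal I(r)\ge\|\mu\|/2$ along a sequence $r\to0$. Finally, $\mathcal I(r)$ is at most the volume of the $r$-neighborhood of the compact set $\Theta(T\times A)$. Hence $|\Theta(T\times A)|\ge\frac14\epsilon_0\Cp_\beta(A)$. \qed

\section{Proof of the results on polar sets}

\subsection{Proof of Theorem \ref{polar}}

We may take $T=[0,1]^N$.

\emph{Step 1: finite-dimensional shifts.} Consider the vectors $e$ of the Hilbert space for which $t\mapsto\E[V(t)W(e)]$ is Lipschitz. They form a subspace that contains the orthogonal complement of the increments of $V$. It also contains the vectors representing $\int V_i(t)\chi(t)\,dt$, where $\chi\in C_c^\infty$ and $\int\chi=0$, because $\int|\xi|\,|\hat\chi|\,f<\infty$. So this subspace is dense, and we choose an orthonormal basis $(e_i)$ in it.

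For $y\in\R^j$, let $F^y$ be the functional $F$ evaluated at the noise shifted by $\sum_{i\le j}y_ie_i$. By the Cameron--Martin theorem, the shift preserves null sets, and $\|F^y\|_{L^p}\le C\|F\|_{L^{2p}}$ for bounded $y$. If $F\in\mathbb D^\infty$, then $\partial_{y_i}F^y=\langle DF,e_i\rangle^y$.

By \textbf{M1}, Sobolev embedding in $y$ and Kolmogorov's theorem in $t$, the fields $u^y(t)$ and $\Sigma^y(t)$ have versions that are smooth in $y$, with all $y$-derivatives locally H\"older continuous in $(t,y)$. Almost surely, locally uniformly in $y$,
\begin{equation}\label{expand}
|u^y(t)-u^y(s)-\Sigma^y(s)(V(t)-V(s))|\le C(\omega)\Delta(s,t)^{1+\kappa'}
\end{equation}
for some deterministic $\kappa'\in\,]0,\frac12]$. Indeed, $V^y-V$ is Lipschitz and all $H_i<1$. So by \textbf{M2}, the left-hand side has $L^p$ norm at most $C_p\Delta^{1+2\kappa'}$ for all $p$, if $\kappa'$ is small. For $\Delta\asymp2^{-k}$, H\"older continuity allows us to restrict $(s,t,y)$ to a grid with $2^{Ck}$ points, at a cost $C(\omega)4^{-k}$. Markov's inequality with $p$ large and the Borel--Cantelli lemma then give \eqref{expand}.

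By \textbf{M1} and \textbf{M3}, the reciprocals of $\det\gamma_{u(t)}$ and $\det\Sigma^y(t)\Sigma^y(t)^T$ are locally H\"older continuous in every $L^p$. They therefore have continuous versions, and a.s.\ these determinants vanish nowhere.

Call $(t,y)\in T\times\R^j$ \emph{regular} if $\partial_yu^y(t)$ has rank $d$. The field $Du$ has a continuous version. Hence a.s., for every $t$, the pair $(t,0)$ is regular for some $j$. Put
\begin{align*}
O_j&=\{u^y(t):(t,y)\text{ is regular}\},\\
Z_j&=\{y:\text{there is }t\text{ such that }(t,y)\text{ is regular and }u^y(t)\in A\}.
\end{align*}
Then $O_j$ is open, and $u(T)\subset\bigcup_jO_j$ a.s. The probability $\PP\{y\in Z_j\}$ vanishes for all $y$ or for none. By Fubini's theorem,
\begin{equation}\label{fub}
\PP\{u(T)\cap A\ne\emptyset\}>0\iff\PP\{|Z_j|>0\}>0\text{ for some }j .
\end{equation}

\emph{Step 2: the implicit function is controlled.} Fix $\omega$ and a regular pair $(t_0,y_0)$, and put $a_0=u^{y_0}(t_0)$. Split the coordinates as $y=(y',y'')$, with $y'\in\R^d$, so that $\partial_{y'}u$ is invertible at $(t_0,y_0)$. For $(t,a,y'')$ near $(t_0,a_0,y_0'')$, the equation $u^y(t)=a$ has a unique solution $y'=\Theta(t,a)$ near $y_0'$. We let $(t,a)$ range over a small neighborhood $T'\times Y$ of $(t_0,a_0)$ in $T\times\R^d$, with rational vertices.

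Fix $y''$. The map $\Theta$ is smooth and bi-Lipschitz in $a$, uniformly in $t$. By \eqref{expand} and \eqref{osc}, $|\Theta(t,a)-\Theta(s,a)|\le C\Delta(s,t)^{3/4}$. Now expand the identity $u^{\Theta(t,a)}(t)=u^{\Theta(s,a)}(s)$, using \eqref{expand} and Taylor's formula in $y'$. This gives \textbf{C1}, with exponent $\kappa'$ and matrix $-(\partial_{y'}u)^{-1}\Sigma$ evaluated at $(s,\Theta(s,a),y'')$. This matrix has rank $d$. So $\Theta$ is controlled.

Corollary \ref{dich} applies to all these maps at once. Let $A^*$ be the set of points $a$ such that $\Cp_\beta(A\cap Y)>0$ for every cube $Y$ with $a$ in its interior. If $a_0\in A^*$, then $|\Theta(T'\times(A\cap Y))|>0$ for every $y''$ near $y_0''$, and so $|Z_j|>0$. If $a_0\notin A^*$ and $Y$ is small, all these sets are null. In that case a neighborhood of $(t_0,y_0)$ contributes a null set to $Z_j$. Countably many neighborhoods cover the regular pairs. Hence a.s.,
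\begin{equation}\label{Zj}
|Z_j|>0\iff O_j\cap A^*\neq\emptyset .
\end{equation}

\emph{Step 3: the set $\mathcal O$.} Let $\mathcal O$ be the union of the interiors of the closed rational balls $\mathsf B$ such that $\PP\{\mathsf B\subset O_j\}>0$ for some $j$. Almost surely every $O_j$ is contained in $\mathcal O$, and hence so is $u(T)$. By \eqref{fub} and \eqref{Zj}, $A$ is non-polar if and only if $A^*\cap\mathcal O\ne\emptyset$. The support of a measure of finite energy on $A$ is contained in $A^*$. So the last condition is equivalent to $\Cp_\beta(A\cap\mathcal O)>0$. \qed

\subsection{Proof of Corollary \ref{cor:she}}\label{sec:she}

Sets of positive capacity are non-polar by \cite[Theorem 1.5]{DP}. For the converse we check the hypotheses of Theorem \ref{polar}, with $\Sigma=\sigma(u)$.

Extend the noise to negative times. Let $G$ be the Green kernel, set to zero for $t\le0$, and for $z\in\R^2$ put
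\[
V(z)=\int(G(z-y)-G(-y))\,W(dy).
\]
The spectral density of $V$ is a multiple of $(\xi_1^2+|\xi_2|^{2\alpha})^{-1}$. So \textbf{G} holds with $H_1=\frac{\alpha-1}{2\alpha}$ and $H_2=\frac{\alpha-1}2$. On lines parallel to the axes, $V$ has the increments of a fractional Brownian motion of index $H_1$ or $H_2$, so \textbf{G} holds there too. Hypothesis \textbf{M1} follows from \cite[(1.3), (1.4), (3.3) and Proposition 4.2]{DP} and the chain rule. Hypothesis \textbf{M3} follows from \cite[Proposition 3.1]{DP} and ellipticity.

For \textbf{M2}, write $\|(t,x)\|=|t|^{1/\alpha}+|x|$. Let $l=\|z-z'\|$ be small, so that $\Delta=\Delta(z,z')\asymp l^{(\alpha-1)/2}$. Put $g(y)=G(z'-y)-G(z-y)$. The standard bounds $|\partial_xG|\le C\|\cdot\|^{-2}$ and $|\partial_tG|\le C\|\cdot\|^{-1-\alpha}$ give $|g(y)|\le Cl\|z-y\|^{-2}$ for $\|z-y\|\ge2l$. Therefore
\[
\int g^2\le C\Delta^2,\qquad\int_{\|z-y\|>\sqrt l}g^2\le Cl^{(\alpha+1)/2}\le C\Delta^3,\qquad\int_{\R_+\times\R}|g|\le Cl\le C\Delta^2 .
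\]
By Burkholder's inequality, up to errors of order $\Delta^{3/2}$ in $L^p$, the increments of $u$ and $V$ are the stochastic integrals of $g\,\sigma(u)$ and of $g$ over $\{\|z-y\|\le\sqrt l\}$. This region lies in the future of $z_*=z-(l^{\alpha/2},0)$. On it, $\|\sigma(u(y))-\sigma(u(z_*))\|_{L^p}\le C_p\Delta^{1/2}$. We may thus replace $\sigma(u(y))$ by $\sigma(u(z_*))$, take this factor out of the integral, and replace it by $\sigma(u(z))$. Each replacement costs $C_p\Delta^{3/2}$. So \textbf{M2} holds. \qed

\subsection{Proof of Theorems \ref{th:kpz} and \ref{th:flow}}

\begin{proof}[Proof of Theorem \ref{th:kpz}]
We use two facts from the solution theory of \eqref{kpz} in \cite{Hai,BGHZ}.

First, $u$ is obtained deterministically from a random model that does not depend on the coefficients or the initial condition. Before $\tau$, it is the reconstruction of a modelled distribution $u\mathbf 1+\sum_l\sigma_l(u)\mathcal I(\Xi_l)+\cdots$ of order above $\frac32$, whose omitted terms have homogeneity above $\frac34$. Let $v$ be the convolution of $\dot W$ with the truncated heat kernel of the model. Then, on compact subsets of $]0,\tau[\,\times\R$,
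\begin{equation}\label{kpzexp}
|u(z')-u(z)-\sigma(u(z))(v(z')-v(z))|\le C\big(|t-t'|^{1/4}+|x-x'|^{1/2}\big)^{3/2},
\end{equation}
where $z=(t,x)$ and $z'=(t',x')$.

Second, $u$ is the limit in probability, before $\tau$, of classical solutions driven by mollified noise. The counterterms in these equations are constants when the coefficients are constants.

In an open strip of spatial width $1$, the noise coincides with a white noise on $\R^2$. Let $V$ be the associated field of Section \ref{sec:she}, with $\alpha=2$ and $Q=6$. In the strip, $(\partial_t-\partial_x^2)(v-V)$ is smooth, and hence so is $v-V$. By \eqref{kpzexp}, the map $\Theta(z,a)=u(z)+a$ is controlled by $V$ on each compact rectangle in the strip before time $\tau$. The rectangle $I\times J$ is covered by finitely many such rectangles with rational vertices, and it contains one. Corollary \ref{dich} gives (a).

For (b), let $y\in\R^d$. Add the constant $\sigma^T(\sigma\sigma^T)^{-1}y$ to the noise during the times $[-1,1+\max I]$. This is a Cameron--Martin shift. By the second fact, it preserves the event $\{\tau>\max I\}$ and changes $u(t,x)$ into $u(t,x)+ty$. As in \eqref{fub}, the probability in (b) is positive if and only if, with positive probability, $\tau>\max I$ and $|\Theta((I\times J)\times A)|>0$, where now
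\[
\Theta((t,x),a)=(a-u(t,x))/t .
\]
This map is again controlled on small rectangles, and Corollary \ref{dich} concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:flow}]
By \cite[Chapters 10--12]{FV}, the equation generates a flow of smooth diffeomorphisms $\varphi_t$. The derivatives of $\varphi_t$ and $\varphi_t^{-1}$ are locally bounded, uniformly in $t\in[0,1]$. The first-order Euler estimate, applied forward or backward in time, gives
\[
|\varphi_s\circ\varphi_t^{-1}(a)-a+\sigma(a)(V(t)-V(s))|\le C|t-s|^{(2h)\wedge1}.
\]
Put $\Theta(t,a)=\varphi_t^{-1}(a)$, so that $\Theta(t,a)=\Theta(s,\varphi_s\circ\varphi_t^{-1}(a))$. Since $(2h)\wedge1>H$, Taylor's formula shows that $\Theta$ is controlled, with $\Sigma(s,a)=-\partial_a\Theta(s,a)\,\sigma(a)$. The set of initial points in the statement is $\Theta([0,1]\times A)$. Apply Corollary \ref{dich}.
\end{proof}

\begin{appendices}
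\section{}

Rescale the coordinates so that the cells of level $k$ become unit cubes, and divide $V$ by $r_k$. Hypothesis \textbf{G} is preserved, with constants that do not depend on $k$ or $\ell$. For a finitely supported signed measure $\nu$ of total mass zero, put
\[
[\nu]^2=\Var\int V_1\,d\nu=\int|\hat\nu|^2f .
\]
Let $n_1=\lceil Q\rceil+2$. Since $1/f\le C(1+|\xi|)^{Q+2}$, Fourier inversion and the Cauchy--Schwarz inequality give, for compactly supported $\psi$,
\begin{equation}\label{sob}
\Big|\int\psi\,d\nu\Big|\le C\,[\nu]\,\|\psi\|_{W^{n_1,2}} .
\end{equation}

\begin{proof}[Proof of Lemma \ref{split}]
For (a), let $\psi_P$ be the translate to $P$ of $c_0\prod_i(t_i(1-t_i))_+^{n_1+1}$. Then \eqref{psi} holds for $\delta\le1/(N(n_1+1))$. The supports have disjoint interiors, so $\|\sum y_P\psi_P\|^2_{W^{n_1,2}}\le Cc_0^2\sum y_P^2$. By \eqref{sob} and duality, if $c_0$ is small,
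\[
\sum_P\Big(\int\psi_P\,d\nu\Big)^2\le\tfrac12[\nu]^2 .
\]
Hence $[\nu]^2-\sum_P(\int\psi_P\,d\nu)^2$ is the covariance form of a field $V^0$ comparable to $V$. The increments of $V^0+\sum\psi_P\xi_P$ have the same law as those of $V$. Sampling the $\xi$'s from their conditional law realizes the decomposition on a product extension.

For (b), argue in the same way with one smooth function that equals $c_0$ on the given cube and vanishes at distance at least $1$ from it.
\end{proof}

We recall the Gaussian Brascamp--Lieb inequality in the form given by Chen, Dafnis and Paouris.

\begin{lemma}[{\cite[Theorem 1(i)]{CDP}}]\label{cdp}
Let $X_1,\dots,X_j$ be jointly Gaussian centered vectors. Suppose that their joint covariance matrix is at most $p$ times its block-diagonal part. Then $\E\prod_i f_i(X_i)\le\prod_i\|f_i(X_i)\|_{L^p}$ for all measurable $f_i\ge0$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{dec}]
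Let $\nu_i$ be as above, with support in $P_i$, and let $\nu=\sum\nu_i$. We first show that
\begin{equation}\label{first}
[\nu]^2\le Cj^{1-\delta}\sum_i[\nu_i]^2 .
\end{equation}
Let $0<\varrho\le1$. Apply \eqref{sob} to a smooth cut-off of $e^{i\xi\cdot(t-t_{P_i})}-1$. This gives $|\hat\nu_i(\xi)|\le C|\xi|\,[\nu_i]$ for $|\xi|_H\le1$. With $c=2/\max_iH_i-2>0$, we obtain
\[
\int_{|\xi|_H\le\varrho}|\hat\nu|^2f\le Cj\varrho^{c}\sum_i[\nu_i]^2 .
\]

Next choose a smooth even function $\mathsf k_0$ supported in $[-1,1]^N$, with $\hat{\mathsf k}_0\ge0$ everywhere and $\hat{\mathsf k}_0>0$ on $\{|\xi|_H\le1\}$. The kernel
\[
\mathsf k(t)=\sum_{l\ge0}4^{-l}\,\mathsf k_0(2^{l/H_1}t_1,\dots,2^{l/H_N}t_N)
\]
is supported in $[-1,1]^N$, and $\hat{\mathsf k}\asymp(1+|\xi|_H)^{-Q-2}$. For the inner product defined by $\mathsf k$, each $\nu_i$ is orthogonal to all but a bounded number of the others. Therefore
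\[
\int_{|\xi|_H>\varrho}|\hat\nu|^2f\le C\varrho^{-Q-2}\int|\hat\nu|^2\,\hat{\mathsf k}\le C\varrho^{-Q-2}\sum_i[\nu_i]^2 .
\]
Taking $\varrho=j^{-1/(2Q+4)}$ proves \eqref{first} for some $\delta>0$. The same inequality holds for $V^0$, with $2C$ in place of $C$.

Set $p=2Cj^{1-\delta}$. By Lemma \ref{cdp}, for bounded $F_i$ and real $\lambda$,
\[
\E\exp\Big(\lambda\sum_i(F_i-\E F_i)\Big)\le\prod_i\big(\E\,e^{p\lambda(F_i-\E F_i)}\big)^{1/p}.
\]
This holds first for functions of finitely many increments, and then in general by martingale convergence. Comparing the terms of order $\lambda^2$ gives \eqref{var}, which extends to $L^2$ by truncation. If $0\le F_i\le1$, Hoeffding's lemma bounds the right-hand side by $\exp(jp\lambda^2/8)$. Optimizing in $\lambda$ gives \eqref{hoef}.
\end{proof}
\end{appendices}

\end{document}
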